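# Berger-type theorems for normal holonomy: Olmos's conjecture and austere submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Console and Di Scala identified the parallel complex submanifolds of $\mathbb{CP}^N$ with orbits of isotropy representations and computed their normal holonomy. We prove that non-transitive normal holonomy forces a submanifold of a sphere to be such an orbit in two much larger classes, with no complex structure and no parallelism assumed. The first class is that of full irreducible homogeneous submanifolds of dimension at least two; this proves a conjecture of Olmos from 1994. The second is that of full complete austere submanifolds, and it contains the Hopf lifts of all full complete complex submanifolds. We also describe the incomplete austere submanifolds with irreducible non-transitive normal holonomy.

## 1. Introduction

Let $M^n$ be a connected immersed submanifold of the unit sphere $S^N\subset\mathbb R^{N+1}$. It is *full* if it lies in no affine hyperplane, and *irreducible* if it is not an extrinsic product in $\mathbb R^{N+1}$. It is *homogeneous* if it is an orbit of a connected Lie subgroup of $SO(N+1)$. It is *austere* [HL] if the eigenvalues of every shape operator, counted with multiplicity, are symmetric about $0$.

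An *s-representation* is the isotropy representation of a semisimple Riemannian symmetric space. *Normal holonomy* means the restricted holonomy group of the normal bundle of $M$ in $S^N$. We call it *non-transitive* if the codimension is at least $2$ and the group is not transitive on the unit sphere of the normal space.

### Previous results

Console and Di Scala [CD, Theorem 1.1] proved that a full complex submanifold of $\mathbb{CP}^N$ with parallel second fundamental form is an open part of the complex orbit of a projectivized irreducible Hermitian s-representation, and they determined its normal holonomy. They conjectured that a full complete complex submanifold with non-transitive normal holonomy is such an orbit. They presented this as the complex version of a conjecture of Olmos [O2] on homogeneous submanifolds of spheres.

The strongest results I know on these two problems are the following.

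* **Complex submanifolds.** Console, Di Scala and Olmos [CDO] proved the complex conjecture. Di Scala and Vittone [DV] treated the incomplete case, where irreducible non-transitive normal holonomy leads to Mok's characteristic varieties.
* **Olmos's conjecture.** It is known when the normal holonomy fixes a nonzero vector [O2, O3], and when $n=2$ [BCO]. Olmos and Riaño-Riaño [OR] proved it for $n=3$, and for irreducible normal holonomy in the maximal codimension $\frac12n(n+1)-1$. In that codimension they also treated minimal submanifolds.

### New results

**Theorem A (Olmos's conjecture).** *Let $M^n\subset S^N$, $n\ge2$, be a full irreducible homogeneous submanifold with non-transitive normal holonomy. Then $M$ is an orbit of an irreducible s-representation.*

**Theorem B.** *Let $M\to S^N$ be a full complete austere submanifold with non-transitive normal holonomy. Then $M$ covers an orbit of an irreducible s-representation.*

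In both cases the normal holonomy is therefore the connected slice representation of the orbit [HO]. This extends the normal holonomy column of the table in [CD].

**Theorem C.** *Let $M\to S^N$ be austere, not necessarily complete, with irreducible non-transitive normal holonomy. Then there are*

* *an orthogonal splitting $\mathbb R^{N+1}=R_0\oplus\mathfrak p$,*
* *an irreducible s-representation of a connected group $\hat K$ on $\mathfrak p$, and*
* *an intersection $\mathfrak b$ of root hyperplanes in a Cartan subspace of $\mathfrak p$,*

*such that the cone over $M$ is contained in $R_0\times(\hat K\cdot\mathfrak b)$ and has the same dimension.*

Theorem B contains the projective theorem of [CDO] (see Section 7). Hence it contains the orbit description in [CD] whenever the normal holonomy is non-transitive. Theorem C extends the corresponding structure theorem of [DV] from complex to austere submanifolds. Like every Berger-type theorem, these results say nothing about transitive holonomy.

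Some hypothesis such as homogeneity or austerity is necessary, because normal holonomy is conformally invariant. In Theorem B, "austere" cannot be replaced by "minimal", as suitably scaled products of minimal submanifolds show. Completeness cannot be dropped, by the examples in [DV].

The proofs study the joint eigenvalues of commuting shape operators as functions on the holonomy bundle. This is a version of the holonomy tubes of [HOT]. The use of multiple eigenvalues in Lemma 4 develops an idea of [OR], and the end of Lemma 3 is the classical nullity argument of Ferus [F].

## 2. Preliminaries

### 2.1 Quoted results

**(Q1)** [O1; BCO] The normal holonomy group $K$ is compact. The normal space splits orthogonally as $V=V_0\oplus V_1\oplus\dots\oplus V_m$, and $K=K_1\times\dots\times K_m$. Each $K_s$ acts on $V_s$ as an irreducible s-representation and trivially on the other summands. If $V_0=0$, then $K$ is the identity component of its normalizer in $O(V)$.

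**(Q2)** [O2, O3] A full irreducible homogeneous $M^n\subset S^N$ with $n\ge2$ and $V_0\ne0$ is an orbit of an irreducible s-representation.

**(Q3)** [HOT, Th; see OR, §1] Say that $M$ has *constant principal curvatures* if the shape operator of every parallel normal field along every curve has constant eigenvalues. If such an $M\to S^N$ is complete, full and irreducible, with non-transitive normal holonomy, then it covers an orbit of an irreducible s-representation.

**(Q4)** [BCO, Theorem 5.5.2 and Corollary 5.5.3] Let $G$ be a full, locally irreducible submanifold of a sphere, of codimension at least $2$ in the sphere. Suppose $G$ has a parallel normal field whose shape operator has constant eigenvalues, not all equal. Then $G$ is open in an orbit of an irreducible s-representation.

**(Q5)** [HO; BCO, §4.1] On a full orbit of an s-representation, normal parallel transport is induced by the group, and the normal holonomy is the connected slice representation. In particular, parallel normal fields are locally equivariant.

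### 2.2 The holonomy bundle

Homogeneous submanifolds are real analytic. So are austere ones, since they are minimal. We therefore consider an analytic immersion $f:M\to S^N$, and we replace $M$ by its universal cover.

Choose Cartan subspaces $\mathfrak a_s\subset V_s$ and put $\mathfrak a=V_0\oplus\mathfrak a_1\oplus\dots\oplus\mathfrak a_m$. Then $K\cdot\mathfrak a=V$, and non-transitivity means $\dim\mathfrak a\ge2$. The root decompositions are
$$\mathfrak k=\mathfrak m\oplus\bigoplus_\beta\mathfrak k_\beta,\qquad V=\mathfrak a\oplus\bigoplus_\beta V_\beta,$$
where $\beta\in\mathfrak a$ runs over the positive roots and $\mathfrak m\cdot\mathfrak a=0$. There are isomorphisms $\mathfrak k_\beta\to V_\beta$, $Z\mapsto Z'$, with $Z\cdot a=\langle\beta,a\rangle Z'$ for $a\in\mathfrak a$.

A *line* always passes through $0$. An *axis* is a one-dimensional $\mathfrak a_s$, $s\ge1$.

**Lemma 1.** *If a line $\ell\subset\mathfrak a$ is not an axis, then $\mathfrak m$ and the $\mathfrak k_\gamma$ with $\gamma\notin\ell$ generate $\mathfrak k$.*

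*Proof.* Let $\beta\in\ell$ be a root. It belongs to a factor of rank at least $2$, with simple noncompact Lie algebra $\mathfrak g$ and Cartan involution $\vartheta$. Put $\mathfrak q=\bigoplus_{\gamma\notin\ell}\mathfrak g_\gamma\neq0$. Then $\mathfrak q+[\mathfrak q,\mathfrak q]$ is an ideal, so it equals $\mathfrak g$.

Hence $\mathfrak g_\beta$ is spanned by brackets $[x,y]$ with $x\in\mathfrak g_\gamma$, $y\in\mathfrak g_\delta$, $\gamma+\delta=\beta$ and $\gamma,\delta\notin\ell$. Now
$$(1+\vartheta)[x,y]=[x+\vartheta x,\,y+\vartheta y]-(1+\vartheta)[x,\vartheta y],$$
and $\gamma-\delta\notin\ell$. So $\mathfrak k_\beta=(1+\vartheta)\mathfrak g_\beta$ lies in the generated subalgebra. ∎

Let $P\to M$ be the holonomy bundle. It is the connected principal $K$-bundle of isometries $u:V\to\nu_xM$ obtained by parallel transport. Identify the pullback $T$ of $TM$ with the horizontal distribution, and let $\nabla$ be the pulled-back Levi-Civita connection. Elements $Z\in\mathfrak k$ are also regarded as vertical vector fields. We write $S(h)$ for the derivative of a function $h$ along $S$.

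For an analytic connection, the infinitesimal and restricted holonomy groups agree [KN, II.10.8]. So the horizontal fields generate $TP$ under brackets. This gives:

**(H)** A function on a connected open subset of $P$ whose horizontal derivatives vanish is constant.

For $\xi\in V$, let $A_\xi$ be the section $u\mapsto A_{u\xi}$ of $\operatorname{End}T$ given by the shape operator. Then $\nabla_ZA_\xi=A_{Z\cdot\xi}$ for $Z\in\mathfrak k$. By the Codazzi equation, $\langle(\nabla_XA_\xi)Y,W\rangle$ is symmetric in $X,Y,W\in T$. By the Ricci equation, $[A_\xi,A_\zeta]=0$ whenever $\zeta\perp\mathfrak k\cdot\xi$.

### 2.3 Weights

The operators $A_a$, $a\in\mathfrak a$, commute. On a suitable connected open set $U\subset P$ we thus have an analytic orthogonal splitting
$$T=\bigoplus_iE_i,\qquad A_a|_{E_i}=\langle\eta_i,a\rangle\,\mathrm{id},$$
with pointwise distinct analytic *weights* $\eta_i:U\to\mathfrak a$. We write $E_0$ for the bundle of the zero weight, with $E_0=0$ if there is none.

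We shrink $U$ finitely many times, so that each analytic condition considered holds everywhere or nowhere. For example, "$\eta_i\in\ell$" means that all values of $\eta_i$ lie in the fixed line $\ell$.

If all weights are constant on $U$, then the characteristic polynomial of each $A_a$ is constant on $P$, by analyticity. So **constant weights imply constant principal curvatures**.

For sections $X$ of $E_i$ and $Y$ of $E_j$, and any $S\in TU$,
$$\langle(\nabla_SA_a)X,Y\rangle=\langle S(\eta_i),a\rangle\langle X,Y\rangle+\langle\eta_i-\eta_j,a\rangle\langle\nabla_SX,Y\rangle.\tag{1}$$

**Vertical derivatives.** By (1), elements of $\mathfrak m$ kill all weights and preserve all $E_i$. For $Z\in\mathfrak k_\beta$,
$$\langle X,Y\rangle\,Z(\eta_i)+\langle\nabla_ZX,Y\rangle\,(\eta_i-\eta_j)=\langle A_{Z'}X,Y\rangle\,\beta.\tag{2}$$
Let $\alpha$ be the second fundamental form. The case $i=j$ gives a function $\sigma_i:U\to V$, with $\mathfrak a$-component $\eta_i$, such that
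$$\alpha(X,X')=\langle X,X'\rangle\,u\sigma_i\quad(X,X'\in E_i),\qquad Z(\eta_i)=\langle\sigma_i,Z'\rangle\,\beta.\tag{3}$$

Call $i\neq j$ *linked via $\beta$* if $\langle A_\xi E_i,E_j\rangle\ne0$ for some $\xi\in V_\beta$. In that case $\eta_i-\eta_j\in\mathbb R\beta$, by (2). Otherwise $\nabla_ZE_i\perp E_j$ for all $Z\in\mathfrak k_\beta$. An *$s$-link* is a link via a root in $\mathfrak a_s$.

**Horizontal derivatives.** Apply the Codazzi equation and (1) to $X,X'\in E_i$ and $Y\in E_j$, $j\ne i$. We obtain a section $\theta_i$ of $E_i^\perp$ with
$$\nabla_XX'\equiv\langle X,X'\rangle\theta_i\pmod{E_i},\qquad Y(\eta_i)=\langle\theta_i,Y\rangle(\eta_i-\eta_j).\tag{4}$$
For distinct $i,j,k$ and $X\in E_i$, $Y\in E_j$, $W\in E_k$, we obtain
$$\langle\nabla_XY,W\rangle(\eta_j-\eta_k)=\langle\nabla_YX,W\rangle(\eta_i-\eta_k)=\langle\nabla_WX,Y\rangle(\eta_i-\eta_j).\tag{5}$$
Call $\{i,j,k\}$ a *triple* if this tensor is nonzero. The three weights of a triple are affinely collinear. Call $i\ne j$ *uncoupled* if they are not linked and belong to no common triple.

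Equations (3) and (4) have two immediate consequences. First, if $\eta_i$ is constant, then $\theta_i=0$ and $\sigma_i=\eta_i$. Second:

**(L)** If $\eta_i\in\ell$ for a line $\ell$, then $\theta_i\in\bigoplus_{\eta_k\in\ell}E_k$ and $\sigma_i-\eta_i\in\bigoplus_{\beta\in\ell}V_\beta$. Moreover $\eta_i$ is killed by every $E_k$ with $\eta_k\notin\ell$ and by every $\mathfrak k_\beta$ with $\beta\notin\ell$.

**Brackets.** For horizontal fields $X,Y$ and $Z\in\mathfrak k$,
$$[Z,Y]=\nabla_ZY,\qquad[X,Y]=\nabla_XY-\nabla_YX+\Omega(X,Y),$$
where $\Omega(X,Y)=-u^{-1}R^\perp(X,Y)u\in\mathfrak k$. For $X\in E_i$ and $Y\in E_j$, the Ricci equation gives
$$\langle\Omega(X,Y)\cdot a,\xi\rangle=\langle\eta_i-\eta_j,a\rangle\langle A_\xi X,Y\rangle.\tag{6}$$

## 3. Uncoupled weights

Regard $f$, and the sections of $T$, as $\mathbb R^{N+1}$-valued functions on $U$. Let $D$ denote ordinary differentiation. Put $\kappa_i=\theta_i+u\sigma_i-f$. Then $\kappa_i\perp E_i$, $|\kappa_i|\geq1$, and
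$$D_XX'\equiv\langle X,X'\rangle\kappa_i\pmod{E_i}\qquad(X,X'\in E_i).$$

**Lemma 2.** *Let $i,j$ be uncoupled, with $\theta_i\perp E_j$.*

(a) *For $X\in E_i$ we have $X(|\kappa_j|^2)=2\langle\theta_j,X\rangle|\kappa_j|^2$.*

(b) *If also $\theta_j\perp E_i$, then $1+\langle\theta_i,\theta_j\rangle+\langle\sigma_i,\sigma_j\rangle=0$.*

*Proof.* Take unit sections $X$ of $E_i$ and $Y$ of $E_j$. By the hypotheses, differentiation along $E_i$ preserves $E_j$. So $Y_1=D_XY$ lies in $E_j$, and it is orthogonal to $Y$. By (6), $\Omega(X,Y)\in\mathfrak m$. Hence
$$[X,Y]=\langle\theta_j,X\rangle Y+Y_1+S,\qquad S\in E_i\oplus\mathfrak m.$$
Modulo $E_j$ we have
$$D_XD_YY\equiv D_X\kappa_j,\qquad D_YD_XY\equiv0,\qquad D_{[X,Y]}Y\equiv\langle\theta_j,X\rangle\kappa_j.$$
Thus $D_X\kappa_j\equiv\langle\theta_j,X\rangle\kappa_j$. Taking the inner product with $\kappa_j$ gives (a).

In case (b), $\kappa_j\perp E_i$ and $D_X\kappa_j\in E_j$. Therefore $0=X\langle\kappa_j,X\rangle=\langle\kappa_j,\kappa_i\rangle$. ∎

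**Lemma 3.** *Let $M$ be complete. Let $\eta_i\in\ell$ and $\eta_j\in\ell'$ be nonzero weights in distinct lines.*

(a) *$E_0$ kills $\eta_i$.*

(b) *If $i,j$ are uncoupled, then $\langle\eta_i,\eta_j\rangle=-1$.*

*Proof.* (a) Let $X$ be the $E_0$-component of $\theta_i$. By (4), we must show $X=0$. Put $F=\bigoplus_{0\ne\eta_k\in\ell}E_k$. By (4) and (L),
$$S(\eta_i)=\langle X,S\rangle\eta_i\quad\text{for all horizontal }S\perp F.\tag{7}$$
Let $Y$ be a unit section of $E_j$. We claim that
$$\nabla_YX\equiv-\langle\theta_j,X\rangle Y\pmod{E_0},\qquad\alpha(X,Y)=0.\tag{8}$$

The $E_j$-component of $\nabla_YX$ is given by (4). Let $W$ be a section of $E_k$, $k\ne0,j$. If $\eta_k\notin\ell'$, then $\{0,j,k\}$ is not a triple, so $\langle\nabla_YW,X\rangle=0$.

If $\eta_k\in\ell'$, then $Y$ and $W$ kill $\eta_i$, and so does $[Y,W]$. By (6), $\Omega(Y,W)$ lies in $\mathfrak m\oplus\bigoplus_{\beta\in\ell'}\mathfrak k_\beta$, so it also kills $\eta_i$. By (5), $\nabla_YW$ and $\nabla_WY$ are orthogonal to $F$. Hence (7) gives $\langle\nabla_YW,X\rangle=\langle\nabla_WY,X\rangle$. On the other hand, (5) gives $\langle\nabla_YW,X\rangle\eta_k=\langle\nabla_WY,X\rangle\eta_j$. Both inner products therefore vanish. This proves the first half of (8).

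Now let $Z\in\mathfrak k_\beta$. If $\beta\notin\ell'$, then $\langle A_{Z'}Y,X\rangle=0$ by (2). If $\beta\in\ell'$, then $[Z,Y]=\nabla_ZY$ kills $\eta_i$, and it is orthogonal to $F$ by (2). So $\langle\nabla_ZY,X\rangle=0$ by (7), and (2) again gives $\langle A_{Z'}Y,X\rangle=0$. This proves (8).

Since $\theta_0=0$ and $\sigma_0=0$, the horizontal lift of a geodesic with initial velocity in $E_0(u)$ stays tangent to $E_0$ for small time. The geodesic is then a great circle, and the parallel transport of $ua$, $a\in\mathfrak a$, is a constant vector along it. By completeness and analyticity, these last two statements hold for all time.

Suppose $X\neq0$ at $u_0$. Take a horizontal curve $u_s$ with initial velocity $Y$. By (8), we can choose unit vectors $X_s\in E_0(u_s)$ with $X_0=X/|X|$ and $\frac d{ds}\big|_0X_s=cY$ in $\mathbb R^{N+1}$, for some real $c$. The geodesics
$$\gamma_s(t)=\cos t\;f(u_s)+\sin t\;X_s$$
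have variation field $(\cos t+c\sin t)Y$. The vector $u_sa$ is normal to $M$ along $\gamma_s$, and $\frac d{ds}\big|_0u_sa=-\langle\eta_j,a\rangle Y$. So at $\gamma_0(t)$ the shape operator of $u_0a$ has the eigenvalue
$$\frac{\langle\eta_j(u_0),a\rangle}{\cos t+c\sin t}$$
whenever the denominator is nonzero. For $a=\eta_j(u_0)$ this is unbounded on $[0,\pi]$, which is impossible. Hence $X=0$.

(b) By (a) and (L), $\theta_i\in F$. In the same way, $\theta_j\in\bigoplus_{0\ne\eta_k\in\ell'}E_k$. So Lemma 2(b) applies and $\langle\theta_i,\theta_j\rangle=0$. By (L), $\langle\sigma_i,\sigma_j\rangle=\langle\eta_i,\eta_j\rangle$. ∎

## 4. Proof of Theorem A

By (Q2) we may assume $V_0=0$. By (Q3) it suffices to prove that all weights are constant.

Let $H$ be the universal cover of the transitive group. An element $h\in H$ maps $P$ to another holonomy bundle $Pg$, where $g\in O(V)$ normalizes $K$. By following a path from the identity to $h$, we may take $g$ in the identity component of the normalizer. Then $g\in K$ by (Q1).

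So $H$ acts on $P$, and $H\times K$ is transitive. The action of $H$ preserves $\nabla$ and each $A_\xi$, and locally it preserves each $\eta_i$ and $E_i$. Consequently:

**(I)** A scalar function built from these data is constant as soon as its vertical derivatives vanish.

### Step 1. Multiple eigenvalues are constant

**Lemma 4.** *If $i\ne j$, $a\in\mathfrak a$, and $\langle\eta_i-\eta_j,a\rangle\equiv0$, then $\lambda=\langle\eta_i,a\rangle$ is constant.*

*Proof.* Let $F\supset E_i\oplus E_j$ be the $\lambda$-eigenbundle of $A_a$, with its projected connection $\nabla^F$. For $\xi\in V$, let $B_\xi$ be the trace-free part of the compression of $A_\xi$ to $F$. Put $V^a=(\mathfrak k\cdot a)^\perp$ and
$$h=\sum_b|B_{\zeta_b}|^2,$$
where $(\zeta_b)$ is an orthonormal basis of $V^a$. Since $\mathfrak a\subset V^a$ and $\eta_i\ne\eta_j$, we have $h>0$.

For $\zeta\in V^a$, the operator $A_\zeta$ commutes with $A_a$, so it preserves $F$. Hence $\nabla^F_SB_\zeta$ is the trace-free part of the compression of $\nabla_SA_\zeta$. In particular $\nabla^F_ZB_\zeta=B_{Z\cdot\zeta}$ for $Z\in\mathfrak k$.

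Taking $\zeta=a$ shows that $B$ vanishes on $\mathfrak k\cdot a$. Therefore $\nabla^F_ZB_\zeta=B_{\bar Z\zeta}$, where $\bar Z$ is the compression of $Z$ to $V^a$. Since $\bar Z$ is skew, $Z(h)=0$. By (I), $h$ is constant.

For $X,X'\in F$ and $Y\in T$, the Codazzi equation for $A_a$ reads
$$Y(\lambda)\langle X,X'\rangle=X(\lambda)\langle X',Y\rangle+\langle\nabla_XX',(\lambda-A_a)Y\rangle.$$
If $Y\in F$, take $X=X'$ of unit length and orthogonal to $Y$. This gives $Y(\lambda)=0$. Taking $Y\perp F$ gives a section $\theta$ of $F^\perp$ with
$$\nabla_XX'\equiv\langle X,X'\rangle\theta\pmod F,\qquad Y(\lambda)=\langle\theta,(\lambda-A_a)Y\rangle.$$
For $Y\perp F$ and $\zeta\in V^a$, the Codazzi equation for $A_\zeta$ now gives
$$\langle(\nabla_YA_\zeta)X,X'\rangle=\langle(\nabla_XA_\zeta)X',Y\rangle=\langle\theta,Y\rangle\langle A_\zeta X,X'\rangle-\langle\theta,A_\zeta Y\rangle\langle X,X'\rangle.$$
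Thus $\nabla^F_YB_\zeta=\langle\theta,Y\rangle B_\zeta$, and $0=Y(h)=2\langle\theta,Y\rangle h$. So $\theta=0$, and all horizontal derivatives of $\lambda$ vanish. Now apply (H). ∎

### Step 2. Restrictions on non-constant weights

Write $\eta^s$ for the $\mathfrak a_s$-component of $\eta$. Let $(Z_b)$ be an orthonormal basis of the Lie algebra of $K_s$ for an invariant inner product. On $V_s$ we have $\sum_bZ_b\cdot Z_b\cdot\xi=-\omega_s\xi$ with $\omega_s>0$. Define a differential operator on $U$ by
$$L_s\phi=\omega_s\phi+\sum_bZ_b(Z_b(\phi)).$$

Let $a\in\mathfrak a_s$ and let $X$ be a unit section of $E_i$. Differentiate $Z\langle\eta_i,a\rangle=\langle A_{Z\cdot a}X,X\rangle$ once more and use (1). This gives
$$Z(Z\langle\eta_i,a\rangle)=\langle A_{Z\cdot Z\cdot a}X,X\rangle+2\sum_{j\ne i}\langle\eta_i-\eta_j,a\rangle\,|(\nabla_ZX)_{E_j}|^2.$$
Sum over $Z=Z_b$ and average over an orthonormal frame of $E_i$. We get
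$$L_s\eta_i^s=\sum_{j\ s\text{-linked to }i}p_{ij}\,(\eta_i-\eta_j),\qquad p_{ij}>0.\tag{9}$$

**Lemma 5.** *Let $\eta_j$ be non-constant.*

(a) *If $j$ has an $s$-link, then $\mathfrak a_s$ is an axis and $\eta_j\in\mathfrak a_s$.*

(b) *If $c\in\mathfrak a$ is constant and $\eta_j-c$ lies in an axis $\mathfrak a_s$, then $c\in\mathfrak a_s$.*

*Proof.* Suppose $j$ is linked via $\beta\in\mathfrak a_s$. By Lemma 4, applied to a basis of $\beta^\perp\subset\mathfrak a$, the weight $\eta_j$ is constant modulo $\mathbb R\beta$. By (3), it is then killed by every $\mathfrak k_\gamma$ with $\gamma\notin\mathbb R\beta$. If $\mathbb R\beta$ were not an axis, Lemma 1 and (I) would make $\eta_j$ constant. So an $s$-link forces $\mathfrak a_s$ to be an axis and $\eta_j$ to be constant modulo $\mathfrak a_s$.

In the situation of (b), $j$ has no $t$-link with $t\ne s$, since otherwise $\eta_j$ would be constant modulo two different axes. Hence (9) gives $0=L_t\eta_j^t=\omega_tc^t$ for all $t\ne s$. This proves (b). Part (a) follows from (b) and the first paragraph. ∎

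**Lemma 6.** *Let $\{i,j,k\}$ be a triple such that $\eta_j-\eta_i$ lies in no axis. Then $\eta_k=(1-\tau)\eta_i+\tau\eta_j$ for a constant $\tau\ne0,1$.*

*Proof.* By collinearity, the identity holds for a function $\tau\ne0,1$. This function is killed by $\mathfrak m$. For $Z\in\mathfrak k_\gamma$, equation (3) gives $Z(\tau)(\eta_j-\eta_i)\in\mathbb R\gamma$. So $Z(\tau)=0$, except possibly when $\gamma$ lies in one particular line, which is not an axis. Apply Lemma 1 and (I). ∎

### Step 3. There is a good weight

Call a weight *good* if it is constant, is nonzero, and lies in no axis. Suppose that no weight is good.

For each $s$ there is an $s$-link. Otherwise the operators $A_\xi$, $\xi\in V_s$, would be scalar on each $E_i$ and so would commute. The normal curvature on the factor $V_s$ would then vanish on $U$, hence on $P$, and $K_s$ would be trivial.

We claim that for every $s$-linked pair, $\mathfrak a_s$ is an axis containing both weights. Their difference lies in $\mathfrak a_s$, so it is enough to prove this for one of them. If one is non-constant, use Lemma 5(a). If both are constant, one has nonzero $\mathfrak a_s$-component. That weight is not good, so it lies in an axis, which must be $\mathfrak a_s$. This proves the claim.

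Thus every $\mathfrak a_s$ is an axis, and $m=\dim\mathfrak a\ge2$. Orient $\mathfrak a_1$. Among the indices with a $1$-link, let $i$ have the largest weight. Choose $j$ in the same way for $\mathfrak a_2$. By (9), $L_1\eta_i\ne0$ and $L_2\eta_j\ne0$. In particular $\eta_i\in\mathfrak a_1$ and $\eta_j\in\mathfrak a_2$ are nonzero. Their difference lies in no axis, so $i,j$ are not linked.

Suppose $\{i,j,k\}$ is a triple. By Lemma 6,
$$L_1\eta_k^1=(1-\tau)L_1\eta_i\ne0.$$
By (9), $k$ has a $1$-link, so $\eta_k\in\mathfrak a_1$. This contradicts $\eta_k^2=\tau\eta_j\ne0$.

Hence $i,j$ are uncoupled. A homogeneous submanifold is complete, so Lemma 3(b) gives $\langle\eta_i,\eta_j\rangle=-1$. But $\mathfrak a_1\perp\mathfrak a_2$. This contradiction shows that a good weight exists.

### Step 4. All weights are constant

Suppose $\eta_j$ is non-constant, and let $\eta_i$ be any good weight. We show that
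$$\langle\eta_i,\eta_j\rangle=-1.\tag{10}$$

By Lemma 5(b), $\eta_j-\eta_i$ lies in no axis. By Lemma 5(a), the indices $i,j$ are therefore not linked.

Suppose $\{i,j,k\}$ is a triple. Lemma 6 gives
$$(1-\tau)\eta_i=\eta_k-\tau\eta_j$$
with $\tau\neq0,1$ constant. So $\eta_k$ is also non-constant. Choose $s$ with $\eta_i^s\neq0$, and apply $L_s$ to the $\mathfrak a_s$-components. The left side remains nonzero, so by (9) one of $j,k$ has an $s$-link. By Lemma 5(a), $\mathfrak a_s$ is an axis containing that weight. The other of the two weights is then congruent modulo $\mathfrak a_s$ to a nonzero constant multiple of $\eta_i$. Lemma 5(b) gives $\eta_i\in\mathfrak a_s$, a contradiction. Hence $i,j$ are uncoupled.

Since $\eta_i$ is constant, $\theta_i=0$ and $\sigma_i=\eta_i$. We check that $\theta_j\perp E_i$.

* If $j$ has a link, then $\eta_j$ lies in an axis. This axis does not contain $\eta_i$, so (L) applies.
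* If $j$ has no link, then $E_j$ is parallel along the fibres of $P$. Locally it is the pullback of a distribution on $M$, so $\kappa_j$ is constant along the fibres. By (I), $|\kappa_j|$ is constant, and Lemma 2(a) gives $\theta_j\perp E_i$.

Lemma 2(b) now proves (10).

Finally, the set of good weights is invariant under the Weyl group $\mathcal W$ of $K$. Indeed, let $c$ be a constant weight. For every $a\in\mathfrak a$, the function $\det(A_a-\langle c,a\rangle)$ vanishes on $U$, hence on $P$. So $c$ is a weight at every point of $P$. Right translation by the normalizer of $\mathfrak a$ in $K$ shows that the same holds for $wc$, for every $w\in\mathcal W$. By analyticity, $wc$ coincides on $U$ with one of the $\eta_k$. Since $\mathcal W$ preserves each axis, $wc$ is good if $c$ is.

As $V_0=0$, the group $\mathcal W$ fixes no nonzero vector, so $\sum_ww\eta_i=0$. Summing (10) over the weights $w\eta_i$ gives $0=-|\mathcal W|$. This contradiction shows that all weights are constant, and Theorem A follows. ∎

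## 5. Proof of Theorem B

Let $M$ be austere. We now allow $V_0\neq0$. The polynomial $\prod_i(t-\langle\eta_i,a\rangle)^{\dim E_i}$ is invariant under $a\mapsto-a$. Hence the negative of each weight is again a weight.

**Lemma 7.** *For an austere submanifold, complete or not, each nonzero weight $\eta_j$ lies in a fixed line $\ell_j$.*

*Proof.* Let $X\in E_k$. Apply (4) to the weights $\eta_j$ and $-\eta_j$. We get
$$X(\eta_j)\in\mathbb R(\eta_j-\eta_k)\ \text{ if }\eta_k\ne\eta_j,\qquad X(\eta_j)\in\mathbb R(\eta_j+\eta_k)\ \text{ if }\eta_k\ne-\eta_j.$$
If $\eta_j$ and $\eta_k$ are linearly independent, both statements apply and $X(\eta_j)=0$. Otherwise at least one applies and $X(\eta_j)\in\mathbb R\eta_j$. So $\eta_j/|\eta_j|$ is constant, by (H). ∎

Now let $M$ be full and complete. The lines $\ell_j$ span $\mathfrak a$. Otherwise $A_a=0$ for some $a\ne0$. Then $ua$ would be a constant normal vector by (H), contradicting fullness. Since $\dim\mathfrak a\geq2$, there are at least two distinct lines.

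Fix a nonzero weight $\eta_i\in\ell$. By (L) and Lemma 3(a), it is killed by $\mathfrak m$, by $E_0$, by the $E_k$ with $\eta_k\notin\ell$, and by the $\mathfrak k_\beta$ with $\beta\notin\ell$. It remains to consider
$$S\in E_k\ \text{ with }0\ne\eta_k\in\ell,\qquad\text{or}\qquad S\in\mathfrak k_\beta\ \text{ with }\beta\in\ell.$$
By (L), such an $S$ kills every weight outside $\ell$.

Choose a weight $\eta_j\notin\ell$. Replacing it by its negative if necessary, assume $\langle\eta_i,\eta_j\rangle\ne-1$. By Lemma 3(b), one of two cases occurs.

* The indices $i,j$ are linked via a root $\gamma$. Then $\gamma\notin\ell$, and $S(\eta_i)=S(\eta_i-\eta_j)\in\ell\cap\mathbb R\gamma=0$.
* There is a triple $\{i,j,l\}$. The affine line through its weights meets $\ell$ only at $\eta_i$. So $\eta_l\notin\ell$ and $\eta_l-\eta_j\notin\ell$. Writing $\eta_i=\eta_j+\tau(\eta_l-\eta_j)$, we get $S(\eta_i)=S(\tau)(\eta_l-\eta_j)$. This vector also lies in $\ell$, so it is zero.

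Thus all weights are constant.

To apply (Q3), we check irreducibility. Suppose an open part of $M$ is an extrinsic product $M_1\times M_2$. The factors lie in spheres $S_1,S_2$ centred at $0$ in complementary orthogonal subspaces. Since the codimension is at least $2$, we may assume that $M_1$ has positive codimension in $S_1$. By fullness, $M_1$ has a normal vector $\xi$ in $S_1$ with $A_\xi\ne0$.

Let $\zeta$ be the unit normal of $S_1\times S_2$ in $S^N$, with sign chosen so that $A_\zeta$ is a positive scalar on $TM_1$ and a negative scalar on $TM_2$. For small $\varepsilon$, the negative eigenvalues of $A_{\zeta+\varepsilon\xi}$ do not depend on $\varepsilon$, but some positive eigenvalue does. This contradicts austerity. Theorem B follows from (Q3). ∎

## 6. Proof of Theorem C

Here $K$ acts irreducibly on $V$, so the roots span $\mathfrak a$.

**An auxiliary submanifold.** Choose $a\in\mathfrak a$ orthogonal to no root and to none of the lines in Lemma 7. For $b\in\mathfrak a$, $X\in E_i$ and $Z\in\mathfrak k_\beta$,
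$$D_X(ub)=-\langle\eta_i,b\rangle X,\qquad D_Z(ub)=\langle\beta,b\rangle\,uZ'.\tag{11}$$
So the map $g(u)=ua$ has constant rank on $U$, with kernel $E_0\oplus\mathfrak m$. After shrinking $U$, its fibres are connected and its image $G$ is a submanifold of a sphere. The normal space of $G$ in $\mathbb R^{N+1}$ is
$$u\mathfrak a\oplus\mathcal E,\qquad\mathcal E=E_0\oplus\mathbb Rf.$$

By (11), each $ub$ descends to a parallel normal field on $G$. Its shape operator has the eigenvalues
$$-\frac{\langle\eta_i,b\rangle}{\langle\eta_i,a\rangle}\quad(\eta_i\ne0),\qquad-\frac{\langle\beta,b\rangle}{\langle\beta,a\rangle}.$$
These are constant by Lemma 7. For generic $b$ they are not all equal, since $\dim\mathfrak a\ge2$.

Fix $g_0\in G$. The vectors $x=\rho f(u)$ with $\rho>0$ and $g(u)=g_0$ fill an open subset $\mathcal O$ of $\mathcal E_{g_0}$. Since $D_Zf=0$, the shape operator of $G$ satisfies
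$$A^G_x(uZ')=0\qquad(x=\rho f(u),\ Z\in\mathfrak k_\beta).\tag{12}$$
In particular $A^G_x$ is singular for every $x\in\mathcal O$.

**$G$ is locally irreducible.** Suppose that near $g_0$ it is an extrinsic product of two factors of positive dimension. Let $\Pi$ be the orthogonal projection onto the ambient space of the first factor. It preserves the tangent and normal spaces of $G$.

By (11), $|\Pi ub|^2$ is constant on an open subset of $P$, hence on $P$, for each $b\in\mathfrak a$. The quadratic form $\xi\mapsto|\Pi u\xi|^2$ on $V$ is therefore $K$-invariant. By irreducibility it equals $c|\xi|^2$ for a constant $c$. Both factors have positive dimension, so $0<c<1$.

The normal vector $\zeta=(\Pi-c)g_0$ is orthogonal to $u\mathfrak a$, so it lies in $\mathcal E_{g_0}$. Its shape operator $c-\Pi$ is invertible. For $x\in\mathcal O$, the operator $A^G_{x+\varepsilon\zeta}$ is then invertible for all small $\varepsilon\ne0$. This contradicts (12).

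**$G$ is open in an orbit.** Let $R_0$ be the space of constant vectors normal to $G$, and put $\mathfrak p=R_0^\perp$. For $e\in R_0$, the function $\langle e,ub\rangle$ is constant on $U$ by (11), hence on $P$. Averaging over $K$ shows that it is zero. So $R_0\subset\mathcal E$, and $G$ is full in $\mathfrak p$.

Moreover $R_0\ne\mathcal E$. Otherwise $f$ would take values in $R_0$, forcing $T=E_0$, and $M$ would be totally geodesic. Hence $G$ has codimension at least $3$ in $\mathfrak p$. By (Q4), it is open in an orbit of an irreducible s-representation of a connected group $\hat K$ on $\mathfrak p$. Let $\hat K$ act trivially on $R_0$.

**The cone over $M$.** Put $\phi_0=u|_{\mathfrak a}$, where $g(u)=g_0$, and consider
$$\mathcal M=\hat K\cdot(\{\phi_0\}\times\mathcal E_{g_0})\subset\operatorname{Hom}(\mathfrak a,\mathbb R^{N+1})\times\mathbb R^{N+1}.$$
This is a vector bundle over the compact orbit $\hat K\cdot\phi_0$. So it is a closed connected analytic submanifold.

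By (Q5), the map $(\rho,u)\mapsto(u|_{\mathfrak a},\rho f(u))$ sends $\mathbb R_{>0}\times U$ into $\mathcal M$. It is a submersion there, because the directions $\partial_\rho$ and $E_0$ map onto the fibre $\mathcal E$. By analyticity, it sends all of $\mathbb R_{>0}\times P$ into $\mathcal M$. The second projection of $\mathcal M$ has rank $n+1$ on an open set, hence at most that rank everywhere. Its image $\hat K\cdot\mathcal E_{g_0}$ therefore contains the cone over $M$ and has dimension $n+1$.

Choose $x\in\mathcal O$, with $\mathfrak p$-component $x'$. Since $x'$ is normal to $G$ at $g_0$, some Cartan subspace $\mathfrak c\subset\mathfrak p$ contains $g_0$ and $x'$. This subspace is a section of the connected slice representation at $g_0$. By (Q5), that representation fixes $\phi_0(\mathfrak a)$ pointwise, so $\phi_0(\mathfrak a)\subset\mathfrak c$. Let $\mathfrak b$ be the orthogonal complement of $\phi_0(\mathfrak a)$ in $\mathfrak c$. Then
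$$\hat K\cdot\mathcal E_{g_0}=R_0\times(\hat K\cdot\mathfrak b).$$

It remains to show that $\mathfrak b$ is an intersection of root hyperplanes. Perturb $x=\rho f(u)$ within $\mathcal O\cap(R_0\oplus\mathfrak b)$ so that every root of $\hat K$ orthogonal to $x'$ is orthogonal to $\mathfrak b$. For $y\in\mathfrak c$, the operator $A^G_y$ acts on the tangent root space of a root $\gamma$ as $-\langle\gamma,y\rangle/\langle\gamma,g_0\rangle$.

Let $\beta$ be a root of $K$ and $0\ne Z\in\mathfrak k_\beta$. Choose $\gamma$ such that $uZ'$ has a nonzero component in its root space. By (12), $\gamma\perp x'$, so $\gamma\in\phi_0(\mathfrak a)$. By (11), $\gamma$ is proportional to $\phi_0(\beta)$. Thus $\phi_0(\mathfrak a)$ is spanned by roots of $\hat K$, as required. ∎

## 7. The complex projective case

We finish by showing how the known projective theorem follows from Theorem B. Let $M\subset\mathbb{CP}^N$ be a full complete complex submanifold with non-transitive normal holonomy. Its Hopf preimage $\tilde M\subset S^{2N+1}$ is full and complete, and has non-transitive normal holonomy [CDO, §4]. The cone over $\tilde M$ is complex, so its shape operators anticommute with the complex structure $J$. Hence $\tilde M$ is austere. By Theorem B, it is an orbit of an irreducible s-representation of a connected group $\hat K$.

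This representation is Hermitian. To see this, note first that $\tilde M$ has no nonzero local parallel normal field $\xi$. Indeed, on the cone, $[A_\xi,A_{J\xi}]=0$ forces $A_\xi=0$, contrary to fullness. By (Q1), the normal bundle then has only finitely many parallel complex structures.

For every $k\in\hat K$, the map $kJk^{-1}$ restricts to one of these structures. By connectedness, $kJk^{-1}=J$ on all normal spaces. Their span is $\hat K$-invariant, so it is the whole space. Thus $\hat K$ commutes with $J$, and $M$ is the complex orbit of a projectivized irreducible Hermitian s-representation. This is the conclusion of [CD] and [CDO].
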